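\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{\bf Local limits of simple triangulations in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local limit of a uniform simplicial triangulation with $n$ vertices of a surface of Euler genus $(\theta+o(1))n$, for every $\theta\geq 0$, whether or not the surface is orientable. We do the same for loopless triangulations, the class for which Benjamini and Curien conjectured such a convergence. We also count both classes up to subexponential factors.
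\end{abstract}

\section{Introduction}

Angel and Schramm~\cite{AS03} built the uniform infinite planar triangulation (UIPT) in two versions: type II, where loops are forbidden, and type III, where multiple edges are forbidden too. Type III triangulations, also called simple, are the surfaces of simplicial topology. Curien~\cite{Cur16} later found a one-parameter family of hyperbolic deformations of the type II UIPT, and conjectured with Benjamini that they are the local limits of uniform triangulations whose genus is proportional to their size. Budzinski and Louf~\cite{BL21} proved the analogous statement for orientable triangulations of type I, where loops and multiple edges are allowed, with the limits defined in~\cite{Bud18}. Their theorem has been extended to bipartite maps with prescribed face degrees~\cite{BL22,Bud24} and to type I triangulations with boundaries~\cite{Lio26}. These works concern orientable surfaces and put no constraint on short cycles, which gives access to recursions such as that of Goulden and Jackson~\cite{GJ08}. To our knowledge, the cases of types II and III have remained open, as has the non-orientable case. Since these types form an exponentially small part of type I, one cannot reach them by simply conditioning. In this paper we treat both types on all surfaces.

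We fix a type $i\in\{2,3\}$ and decide whether our surfaces are orientable ($\beta=1$) or non-orientable ($\beta=2$). Let $T_{n,h}$ be a uniform rooted triangulation of type $i$ with $n$ vertices on the surface of Euler genus $h$. If $\beta=1$, then $h$ is twice the genus and is always assumed to be even. A random triangulation $T$ of the plane, of type $i$, is called \emph{$x$-Boltzmann} if there are constants $C_p$ such that
\begin{equation}\label{eq:boltz}
\P(t\subset T)=C_p\,x^{|t|}
\end{equation}
for every triangulated disc $t$ with $|t|$ vertices and perimeter $p$, assumed to have no chord if $i=3$ (see Section~\ref{sec:not}). We will see that there is at most one such law for each $x>0$, and we denote it by $\TT_x$. For $0<a\leq \frac14$, we set
\[ s=\sqrt{1-4a},\qquad \Lambda(a)=\frac1s\log\frac{1+s}{1-s},\qquad S(a)=1+8a-6a\Lambda(a), \]
with $\Lambda(1/4)=2$, and
\[
x(a)=\frac{a}{(1+2a)^3},\quad b(a)=1+2a\quad\text{if } i=2,\qquad\quad
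x(a)=a(1-a)^3,\quad b(a)=1-a\quad\text{if } i=3.
\]

\begin{thm}\label{thm:main}
Let $h_n\geq1$ satisfy $h_n/n\to\theta\in[0,+\infty)$. There is a unique $a\in(0,1/4]$ such that
\begin{equation}\label{eq:param}
\frac{S(a)}{b(a)}=\frac{\theta}{1+\theta}.
\end{equation}
With $x=x(a)$, the triangulation $\TT_x$ exists, and $T_{n,h_n}$ converges in distribution to $\TT_x$ for the local topology.
\end{thm}

For $i=2$, the limits are the triangulations of~\cite{Cur16}, so the case $\beta=1$ is the Benjamini--Curien conjecture for loopless triangulations. For $i=3$ and $\theta=0$, the limit is the type III UIPT. The limit does not depend on $\beta$. The assumption $\theta<+\infty$ is necessary, since otherwise the degree of the root diverges by Euler's formula.

\paragraph{Quenched convergence.} The limit can be read on a single sample.

\begin{thm}\label{thm:quenched}
In the setting of Theorem~\ref{thm:main}, for every $r\geq1$ and every finite map $m$, the proportion of rootings of $T_{n,h_n}$ for which the ball of radius $r$ is $m$ converges in probability to $\P(B_r(\TT_x)=m)$.
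\end{thm}

\paragraph{Asymptotic enumeration.} Let $\tau(n,h)$ be the number of unrooted triangulations of type $i$ with $n$ vertices on the surface of Euler genus $h$, each counted with weight $1/|\mathrm{Aut}|$. For $i=3$, the number of simplicial complexes on $\{1,\dots,n\}$ homeomorphic to this surface is $n!\,\tau(n,h)$. Asymptotics are known for fixed genus (see~\cite{FKMS18}), and for orientable type I triangulations of linear genus~\cite{BL21}.

\begin{thm}\label{thm:count}
In the setting of Theorem~\ref{thm:main}, we have $\tau(n-1,h_n)/\tau(n,h_n)\to x$ and
\[ \tau(n,h_n)=h_n!\,\exp\big(\varphi(\theta)n+o(n)\big),\qquad \varphi(\theta)=\theta\log\frac{6\beta a}{x\,s\,S(a)}-\log x, \]
where the first term of $\varphi$ is understood to be $0$ if $\theta=0$.
\end{thm}

\paragraph{Sketch of the proof.} The general plan is that of~\cite{BL21}: prove that subsequential limits exist and are mixtures of Boltzmann triangulations, then identify the parameter by Euler's formula. The central idea comes from Budzinski~\cite{Bud24}. One picks several independent roots, and observes that two patterns at one root and one pattern at each of two roots are counted by the same ratio. We apply this to vertices of degree $3$. Such a vertex can be moved from anywhere in the surface into the neighbourhood of the root, so the \emph{global} density of these vertices is the \emph{local} Boltzmann weight (Proposition~\ref{prop:pair}). In this form, the argument does not need a classification of Markovian triangulations.

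The other difficulty is tightness. It rests on a lower bound on $\tau(n-1,h)/\tau(n,h)$, but a simple triangulation may have no contractible edge at all. We first prove the bound on average over linearly many values of $n$. The computation with two roots then gives a near-monotonicity of the ratio, as in Kesten's ratio limit theorem~\cite{Kes63} (see also~\cite{BCR08}), which makes the bound hold for each $n$. Finally, planarity and one-endedness of the limits follow from rough counting and from the exponent $5/2$ of planar enumeration. A different route to one-endedness without the Goulden--Jackson recursion, for type I, is given in~\cite{Bud22}.

\section{Notation}\label{sec:not}

\paragraph{Triangulations.} A \emph{triangulation} is a map on a connected surface whose faces have degree $3$. Unless we say otherwise, it has type $i$. \emph{Cycles} are simple. A \emph{flag} is a corner with a local orientation, and a \emph{rooted} map has a distinguished flag, whose vertex is denoted by $\rho$. A triangulation with $n$ vertices and Euler genus $h$ has $F_n=2(n+h-2)$ faces, $3F_n/2$ edges and $6F_n$ flags. The \emph{weight} of a set of unrooted maps is the sum of their $1/|\mathrm{Aut}|$. Thus there are $6F_n\tau(n,h)$ rooted triangulations, and bijections between marked maps preserve weights. When $h$ is fixed, we write $\tau(n)=\tau(n,h)$ and $r_n=\tau(n-1)/\tau(n)$.

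The ball $B_r(T)$ consists of the faces having a vertex at distance less than $r$ from $\rho$. A sequence of rooted maps converges \emph{locally} if each ball is eventually constant. Infinite triangulations are always locally finite.

\paragraph{Patterns and hulls.} A \emph{pattern} is a rooted triangulation $t$ of a closed disc bounded by a cycle. We write $t\subset T$ if $t$ embeds in $T$ with matching roots. A \emph{chord} is an inner edge with both ends on the boundary. We call $t$ \emph{free} if $i=2$ or if $t$ has no chord. Gluing a free pattern along a boundary cycle of a triangulation of type $i$ preserves the type. Equation~\eqref{eq:boltz} is required for free patterns.

Let $T$ be a triangulation of the plane, and let $t$ be either $\rho$ or a pattern contained in $T$. The \emph{hull} of $t$ is the union of the faces meeting $t$ and of the finite components formed by the other faces. Both the hull and its complement are connected in the dual, so the hull is a pattern. It has no chord: a chord would avoid the connected set $t$, yet each of its sides would contain a face meeting $t$. The iterated hulls of $\rho$ exhaust $T$, and if $t$ is a possible value of the $k$-th one, then this value is taken exactly when $t\subset T$. Hence the probabilities of free patterns determine the law of $T$.

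\paragraph{Planar enumeration.} For $p\geq2$, let $z_p(m)$ count the triangulations of the $p$-gon with $m$ inner vertices, rooted on the boundary. Chords are allowed. A single edge counts as a triangulation of the $2$-gon, and is the only one if $i=3$. Let $Z_p=\sum_m z_p(m)x^m$ and $Z(y)=\sum_{p\geq 2}Z_py^p$. We use the following classical facts~\cite{Tut62,Bro64,Mul65}; see also~\cite[Section 2]{AS03}. With $x_c=x(1/4)$, for every $p\geq i$ we have
\begin{equation}\label{eq:52}
z_p(m)\sim c_p\,m^{-5/2}x_c^{-m},\qquad c_p>0.
\end{equation}
The function $a\mapsto x(a)$ is an increasing bijection from $(0,1/4]$ to $(0,x_c]$, and for $x=x(a)$,
\begin{align}
i=2:&\quad Z^2+(x-y)Z+y^3-xZ_2y^2=0, && Z_2=(1-a)(1+2a),\label{eq:Z2}\\
i=3:&\quad Z^2+\big(x-(1+xZ_3)y\big)Z+y^3-xy^2=0, && Z_2=1,\quad Z_3=\frac{1-2a}{(1-a)^3}.\label{eq:Z3}
\end{align}

\section{Setup}\label{sec:setup}

We fix $(h_n)$ as in Theorem~\ref{thm:main} and write $T_n=T_{n,h_n}$. We also fix $M>\theta+1$. Throughout, $n$ is large and $1\leq h\leq Mn$, except for the triangulations with few vertices of Lemma~\ref{lem:rough}. Constants may depend on $M$.

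\begin{prop}\label{prop:tight}
The sequence $(T_n)$ is tight for the local topology, and every subsequential limit is almost surely a triangulation of the plane.
\end{prop}

Let $Y_n$ be the number of vertices of degree $3$ in $T_n$, and let $\xi_n=Y_n/F_n\in[0,1]$. Let $e_n,e'_n$ be two independent uniform flags of $T_n$. By Proposition~\ref{prop:tight}, every subsequence has a further subsequence along which, in distribution,
\begin{equation}\label{eq:joint}
\big(\xi_n,(T_n,e_n),(T_n,e'_n)\big)\longrightarrow(\xi,T,T').
\end{equation}

\begin{prop}\label{prop:pair}
Almost surely $\xi>0$. Conditionally on $\xi$, the triangulations $T$ and $T'$ are independent and $\xi$-Boltzmann.
\end{prop}

\begin{prop}\label{prop:unique}
If an $x$-Boltzmann triangulation exists, then $x=x(a)$ for some $a\in(0,1/4]$, its law is determined by $x$, and
\[ 1-6\,\E\left[\frac1{\deg\rho}\right]=\frac{S(a)}{b(a)}. \]
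\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:quenched} using these propositions]
Put $z=1-4a$. Expanding $\Lambda=2\sum_{k\geq0}z^k/(2k+1)$ gives
\[ S=6\sum_{k\geq2}\frac{z^k}{4k^2-1}, \]
while $b$ equals $(3-z)/2$ or $(3+z)/4$. For $k\geq 2$, the function $z^k/b$ is increasing on $[0,1]$. So $S/b$ increases strictly from $0$ to $1$ as $z$ goes from $0$ to $1$, and~\eqref{eq:param} has a unique solution.

Given the unrooted triangulation $T_n$, the inverse degree of the vertex of $e_n$ has mean $n/(3F_n)$, which tends to $1/(6(1+\theta))$. Since $\xi_n$ does not depend on the root, for every continuous $f$ we obtain
\[ \E\left[\frac{f(\xi)}{\deg_T\rho}\right]=\frac{\E[f(\xi)]}{6(1+\theta)}. \]
By Propositions~\ref{prop:pair} and~\ref{prop:unique}, this forces $\xi=x(a)$ almost surely, with $a$ given by~\eqref{eq:param}. The limit in~\eqref{eq:joint} is therefore the same along all subsequences, and $T,T'$ are independent copies of $\TT_x$. This proves Theorem~\ref{thm:main}. It also shows that the first two moments of the proportion in Theorem~\ref{thm:quenched} tend to $\P(B_r(\TT_x)=m)$ and to its square.
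\end{proof}

\section{Boltzmann triangulations of the plane}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $T$ be $x$-Boltzmann. A single triangle is always contained in $T$, so $C_3=x^{-3}$. Fix a free pattern $t$ of perimeter $p$ and an edge $vv'$ of its boundary. On the event $t\subset T$, let $w$ be the third vertex of the face lying outside $t$ along $vv'$.

If $w\in t$, this face separates a finite $j$-gon, on its left or on its right, from an infinite $(p+1-j)$-gon. Adding to $t$ the face and any triangulation of the $j$-gon gives a free pattern, because $w$ is the only vertex of the $j$-gon that stays on the boundary. If $w\notin t$, adding the face gives a pattern $t_1$ of perimeter $p+1$ with $|t|+1$ vertices. For $i=2$ it is free, so
\begin{equation}\label{eq:peel2}
C_p=xC_{p+1}+2\sum_{j=2}^{p-1}Z_jC_{p+1-j}\qquad(p\geq2).
\end{equation}

For $i=3$, the pattern $t_1$ has exactly one chord, $vv'$. Let $t_2$ be a free pattern of perimeter $p+1$, and identify its boundary with that of $t_1$. Decompose the events $t_1\subset T$ and $t_2\subset T$ according to the hull of the pattern, which is free. The layers that can be added to $t_1$ to form its hull are those that can be added to $t_2$ and contain no edge $vv'$. Hence
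\[ x^{-|t_1|}\,\P(t_1\subset T)=x^{-|t_2|}\,\P(t_2\subset T\text{ and } v,v' \text{ are not adjacent in }T). \]
An edge $vv'$ outside $t_2$ cuts the complement of $t_2$ into a triangle and a $p$-gon. Exactly one of them is finite, and adding it to $t_2$ gives a free pattern. So the right-hand side equals $C_{p+1}-Z_3C_p-Z_pC_3$, and
\begin{equation}\label{eq:peel3}
C_p=x\,(C_{p+1}-Z_3C_p-Z_pC_3)+2\sum_{j=2}^{p-2}Z_jC_{p+1-j}\qquad(p\geq3).
\end{equation}

All the terms above are finite, being probabilities up to powers of $x$. If $i=2$, then~\eqref{eq:peel2} gives $C_2=x^{-2}$ and then $Z_2<\infty$. If $i=3$, then $Z_3<\infty$. By~\eqref{eq:52}, we have $x\leq x_c$, so $x=x(a)$ for some $a$. The recursions determine all the $C_p$, and hence the law of $T$.

We now solve them. Let $C(y)=\sum_{p\geq i}C_py^p$. Substitute $y=au/(1+2a)^2$ if $i=2$ and $y=a(1-a)^2u$ if $i=3$, and set
\[ R(u)=(1-u)\sqrt{1-4au}. \]
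Expanding shows that the discriminants of~\eqref{eq:Z2} and~\eqref{eq:Z3} both equal $x^2R^2$. Therefore $2Z+x-y=xR$ if $i=2$, and $2Z+x-(1+xZ_3)y=xR$ if $i=3$. Multiplying~\eqref{eq:peel2} and~\eqref{eq:peel3} by $y^{p+1}$ and summing gives $xR\,C=xC_2y^2$ and $xR\,C=xC_3yZ$ respectively. That is,
\[ C(y)=\frac{y^2}{x^2R}\quad(i=2),\qquad\qquad C(y)=\frac{y}{2x^2}\left(1-\frac{1-(1+2a)u}{R}\right)\quad(i=3). \]

The possible hulls of $\rho$ are the wheels with $p\geq i$ spokes in which each spoke is replaced by a triangulation of the $2$-gon. Counting their rootings at $\rho$ with weight $1/\deg\rho$ is the same as counting their rootings at a boundary edge with weight $1/p$. Thus
\[ \E\left[\frac1{\deg\rho}\right]=\sum_{p\geq i}\frac1p\,C_p\,x^{p+1}Z_2^p=x\int_0^{xZ_2}C(y)\frac{\mathrm dy}{y}. \]
For both types, $y=xZ_2$ corresponds to $u=1-a$, which is inside the disc of convergence. The change of variable $u\mapsto\sqrt{1-4au}$ gives
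\[ \int_0^{1-a}\frac{\mathrm du}{\sqrt{1-4au}}=1,\qquad\int_0^{1-a}\frac{\mathrm du}{R(u)}=\Lambda(a). \]
So the expectation equals $\frac{a}{1+2a}(\Lambda-1)$ if $i=2$, and $\frac{a}{1-a}\left(\Lambda-\frac32\right)$ if $i=3$. In both cases this is $\frac16(1-S/b)$.
\end{proof}

\section{Moving vertices between roots}

Erasing a vertex of degree $3$ with its edges gives a triangulation of the same type and of the same surface, with a marked face. More generally, triangulations with $k$ marked, pairwise non-adjacent vertices of degree $3$ correspond bijectively to triangulations with $k$ fewer vertices and $k$ distinct marked faces. Both results of this section rest on this bijection.

\begin{proof}[Proof of Proposition~\ref{prop:pair} using Proposition~\ref{prop:tight}]
Let $t,t'$ be free patterns of perimeters $p,p'$, and let $k\geq0$. The quantity
\begin{equation}\label{eq:moment}
\E\big[\xi_n^k\,\1_{t\subset(T_n,e_n)}\1_{t'\subset(T_n,e'_n)}\big]
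\end{equation}
is $(36F_n^{k+2}\tau(n))^{-1}$ times the number of triangulations equipped with a copy of $t$, a copy of $t'$ and $k$ vertices of degree $3$. We may require the two copies to be vertex-disjoint, and the $k$ vertices to be distinct, pairwise non-adjacent and outside the copies. This changes~\eqref{eq:moment} by $o(1)$. Indeed, the number of flags within a fixed distance of $e_n$ is tight, and only $O(n^{k-1})$ tuples of vertices are excluded.

Now erase the $k$ vertices and the interiors of $t$ and $t'$. What remains is a triangulation with two disjoint rooted boundary cycles of lengths $p,p'$, with $n-|t|-|t'|-k$ inner vertices and $k$ distinct marked faces. Since $t$ and $t'$ are free, this is a bijection. Let $N_{p,p'}(m)$ be the number of such bordered triangulations with $m$ inner vertices and no marked face. The marked faces can be chosen in $(1+o(1))F_n^k$ ways, so~\eqref{eq:moment} equals
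\[ (1+o(1))\,\frac{N_{p,p'}(n-|t|-|t'|-k)}{36F_n^2\,\tau(n)}+o(1). \]
It follows that $\E[\xi^k\1_{t\subset T}\1_{t'\subset T'}]$ is a function of $p$, $p'$ and $|t|+|t'|+k$ alone.

Let $t_1,t_2$ be free patterns of the same perimeter with $|t_2|=|t_1|+j$ and $j\geq0$. For every $k\geq 0$, we have shown that
\[ \E[\xi^k\1_{t_2\subset T}\1_{t'\subset T'}]=\E[\xi^{k+j}\1_{t_1\subset T}\1_{t'\subset T'}]. \]
Polynomials are dense among continuous functions on $[0,1]$, so almost surely
\begin{equation}\label{eq:cond}
\P(t_2\subset T,\ t'\subset T'\mid\xi)=\xi^{j}\,\P(t_1\subset T,\ t'\subset T'\mid\xi).
\end{equation}
First take for $t'$ a single triangle, which is always contained in $T'$. Comparing with a wheel, we see that on $\{\xi=0\}$ the triangulation $T$ contains no free pattern with two or more inner vertices. This is impossible, as the second hull of $\rho$ is such a pattern. So $\xi>0$, and~\eqref{eq:cond} says that $T$ is $\xi$-Boltzmann given $\xi$. The same holds for $T'$ by symmetry.

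For general $t'$, equation~\eqref{eq:cond} says that $T$ is still $\xi$-Boltzmann given $\xi$ and the event $t'\subset T'$. By Proposition~\ref{prop:unique}, its conditional law does not depend on $t'$. This gives the independence.
\end{proof}

The next lemma does not use Proposition~\ref{prop:tight}, and will be needed to prove it.

\begin{lem}\label{lem:mono}
Let $h\geq1$ and $n\geq6$ be such that $\tau(n-1)>0$, and let $Y$ count the vertices of degree $3$ in $T_{n,h}$. Then $\E[Y]=F_{n-1}r_n$, we have $r_n\leq1$, and $r_n\leq r_{n-1}+3/n$.
\end{lem}

\begin{proof}
The identity is the bijection for $k=1$, and $r_n\leq1$ because $Y\leq n\leq F_{n-1}$. At most $4Y$ ordered pairs of vertices of degree $3$ are equal or adjacent. The bijection for $k=2$ thus gives
\[ F_{n-1}^2r_n^2=\E[Y]^2\leq\E[Y^2]\leq F_{n-2}^2\,r_nr_{n-1}+4F_{n-1}r_n. \]
We conclude by dividing by $F_{n-1}^2r_n$.
\end{proof}

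\section{Rough enumeration}

\paragraph{Blowing up vertices.} Let $L\geq10$, and consider a triangulation with $E$ edges, possibly of type I. Around each vertex of degree at least $3L$, cut the cyclic sequence of half-edges into $q\geq3$ arcs with lengths in $[L,2L]$. Replace the vertex by a $q$-cycle bounding a new face, with one arc attached to each vertex of the cycle. Fill the new face with a band of $2q$ triangles around $q$ new vertices, and triangulate the inner $q$-gon by a zigzag. Finally, some old faces now have degree $4$, $5$ or $6$; put in each of them a new vertex joined to all its corners.

We call the result the \emph{$L$-blow-up}. This operation preserves the surface and the types II and III, makes all degrees at most $7L$, and creates $O(E/L)$ vertices and edges. It can be undone if we know which edges are new and which of these lie on the $q$-cycles. So it is at most $\exp(O(E\log L/L))$-to-one, up to polynomial factors due to rooting.

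\begin{lem}\label{lem:rough}
\begin{enumerate}
\item There is an absolute constant $C$ such that, for all $n\geq1$ and $h\geq0$, the type I triangulations with $n$ vertices and Euler genus $h$ have weight at most
\[ (h+1)^C\,h!\,(6\beta)^h\,C^n\binom{3h+2n}{2n}. \]
\item For every $\eps>0$, if $h$ is large enough and $n\geq\eps h$, then $\tau(n,h)\geq h!\,(6\beta)^he^{-\eps h}$.
\end{enumerate}
\end{lem}

\begin{proof}
Glue $N=2h-2$ triangles along a uniform pairing of their sides, respecting orientations if $\beta=1$ and with uniform orientations if $\beta=2$. The dual graph is a cubic configuration model. It is connected with probability tending to $1$, and its girth exceeds any given constant with probability bounded away from $0$~\cite{Bol80}. By Stirling's formula, the total weight of the connected gluings is
\begin{equation}\label{eq:glue}
\Theta\left(\beta^{N/2}\,\frac{(3N-1)!!}{3^NN!}\right)=h^{O(1)}\,h!\,(6\beta)^h .
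\end{equation}
In particular, for $\beta=2$ the orientable gluings form a vanishing proportion.

We prove the first item. For $h\leq1$, it is the classical exponential bound~\cite{BC86}. For $h\geq2$, take the dual cubic map and erase the edges dual to a spanning tree, so that one face remains. Then remove leaves repeatedly and smooth out the vertices of degree $2$. We obtain a cubic one-face map with $2h-2$ vertices, and we have lost $2n-2$ vertices. The number of these cubic maps is bounded using~\eqref{eq:glue}. To go back, we distribute at most $2n-2$ points over the $3h-3$ edges, choose on which side each point has its third half-edge, and draw in the face a planar map with $O(n)$ edges. There are at most $C^n\binom{3h+2n}{2n}$ ways to do so.

For the second item, a connected gluing of $2h-2$ triangles with $v$ vertices has Euler genus $h+1-v$. By the first item, these gluings make up a proportion at most $h^{O(1)}(Ch/v^2)^v$ of~\eqref{eq:glue}, for a larger $C$. Hence, for fixed $L$, a positive proportion of the gluings have the required orientability, at most $h^{2/3}$ vertices, and dual girth larger than $20L$.

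The $L$-blow-up of such a gluing is simple. Indeed, all vertices have degree at least $3L$, so all are blown up, and each arc spans a dual path with at most $2L$ edges. A loop or a double edge would only involve one such path, or two that intersect. Their union is a tree, so the loop or double edge would lift to the corresponding blow-up of the triangulation dual to the $3$-regular tree, which is simple.

We bring the Euler genus up to $h$ by taking connected sums with at most $h^{2/3}$ fixed simple tori or projective planes. The result is simple and has $O(h/L)$ vertices, and the whole construction is at most $\exp(O(h\log L/L))$-to-one. It remains to take $L$ large and to use that $\tau(n)$ is nondecreasing in $n$, by Lemma~\ref{lem:mono}.
\end{proof}

Since $h!\geq n^he^{-n-h}$, the lemma gives $\tau(n,h)\geq e^{-O(n)}n^h$ for $h\leq Mn$; for bounded $h$, use monotonicity in $n$. We call a set of triangulations with $\Theta(n)$ vertices and Euler genus $h$ \emph{negligible} if its weight is at most $n^{h-cn}$ for some $c>0$ and all large $n$. Its weight is then superexponentially small compared with $\tau(n,h)$.

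\begin{lem}\label{lem:handles}
Fix $\ell\geq 2$ and $\delta>0$. The triangulations containing $\delta n$ vertex-disjoint cycles of length at most $\ell$ whose union does not disconnect the surface form a negligible set.
\end{lem}

\begin{proof}
Take $k=\lceil\delta n\rceil$ such cycles, of which $k_1$ are one-sided and $k_2$ are two-sided. Cut along them and cone off each boundary. We get a connected triangulation, orientable or not, with $O(n)$ vertices and Euler genus $h-k_1-2k_2$. By Lemma~\ref{lem:rough}, there are at most $e^{O(n)}n^{h-k_1-2k_2}$ of those. To undo the operation, we mark a flag at each cone vertex, in $e^{O(n)}$ ways, and pair up $2k_2$ of these flags, in at most $e^{O(n)}n^{k_2}$ ways. The total is $e^{O(n)}n^{h-k}$.
\end{proof}

We will use the following criterion. Suppose that each cycle of a disjoint family is crossed an odd number of times by some closed curve that avoids the other cycles. Then the cycles are independent in homology modulo $2$, so their union does not disconnect the surface.

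\section{Tightness and topology of the limits}

We first prove a version of the bounded ratio lemma of~\cite{BL21} for types II and III. Call an edge \emph{contractible} if it is not parallel to another edge (for $i=2$), or if its ends have exactly two common neighbours (for $i=3$). Contracting it and collapsing its two faces preserves the type and the surface. A vertex is \emph{stuck} if none of its edges is contractible.

\begin{lem}\label{lem:stuck}
If $v$ is stuck, there are two cycles of length $i$ through $v$ that meet only at $v$ and cross there.
\end{lem}

\begin{proof}
If $i=3$, the neighbours of $v$ form a cycle, and each of them is adjacent to a non-consecutive one. A non-crossing set of diagonals of a polygon always misses a vertex, so two of these edges are interlaced. Together with $v$, they form the two cycles.

If $i=2$, partition the edges at $v$ according to their other end. No class is a singleton, and consecutive edges are in different classes because there is no loop. A non-crossing partition has a class made of consecutive elements, so two classes are interlaced. They provide the two cycles.
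\end{proof}

\begin{lem}\label{lem:ratio}
There is $c>0$ such that $r_n\geq c$ for $n$ large and $1\leq h\leq Mn$.
\end{lem}

\begin{proof}
Let $D_0=12(1+M)$. In a triangulation with $m\geq n$ vertices and Euler genus $h$, at least half of the vertices have degree at most $D_0$. Fix $\delta\leq1/(40D_0)$ and set $k=\lfloor\delta n\rfloor$. Choose $L=L(\delta)$ so large that, on triangulations with $n+k$ vertices, the $L$-blow-up adds at most $k$ vertices and is at most $2^k$-to-one. Put $D=7L$. Let $W(m,\sigma)$ be the weight of the triangulations with $m$ vertices whose \emph{excess} $\sum_v(\deg v-D)_+$ is at most $\sigma$. Then
\begin{equation}\label{eq:blow}
\tau(n+k)\leq n^{O(1)}\,2^k\max_{k\leq j\leq2k}W(n+j,0).
\end{equation}

Let $n<m\leq n+2k$ and $\sigma\leq2D_0k$, and consider a triangulation counted by $W(m,\sigma)$. Its vertices of degree larger than $2D$ have total degree at most $2\sigma\leq n/10$. So at least $2n/5$ vertices have degree at most $D_0$ and no neighbour of degree larger than $2D$. Suppose that $n/10$ of these are stuck. We can then choose $c(D)n$ stuck vertices with disjoint closed neighbourhoods, where $c(D)>0$. By Lemmas~\ref{lem:stuck} and~\ref{lem:handles}, this only happens on a negligible set.

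Outside this set, at least $n/4$ vertices of degree at most $D_0$ have a contractible edge. Contracting it increases the excess by at most $D_0$, and can be undone given a flag and the degree of the lost vertex. Hence
\[ W(m,\sigma)\leq C_0\,W(m-1,\sigma+D_0)+n^{h-c'n}, \]
where $c'>0$ may depend on $\delta$, but $C_0\geq 1$ depends only on $M$. We iterate this at most $2k$ times and use~\eqref{eq:blow}. For $n$ large, we obtain
\[ \tau(n+k)\leq(3C_0^2)^k\,\tau(n). \]
On the other hand, Lemma~\ref{lem:mono} gives $r_m\leq r_n+3\delta$ for $n<m\leq n+k$, so $\tau(n+k)\geq(r_n+3\delta)^{-k}\tau(n)$. Therefore $r_n\geq(3C_0^2)^{-1}-3\delta$. As $C_0$ does not depend on $\delta$, taking $\delta$ small finishes the proof.
\end{proof}

We next rule out short cycles that are large on both sides. A cycle is \emph{$K$-essential} if it does not bound a disc with fewer than $K$ vertices.

\begin{lem}\label{lem:essential}
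Fix $\ell\geq 3$ and $\delta>0$. Let $\mathcal E_{n,K}$ be the event that $T_n$ contains $\delta n$ vertex-disjoint $K$-essential cycles of length at most $\ell$. Then
\[ \lim_{K\to\infty}\limsup_{n\to\infty}\P(\mathcal E_{n,K})=0. \]
\end{lem}

\begin{proof}
Let $j$ be large and let $m=8j/\delta$. By an \emph{annulus}, we mean a triangulated annulus bounded by two disjoint cycles of length at most $\ell$ and rooted on the boundary. Let $\mathcal A_j$ be the set of annuli with at most $m$ vertices that contain, in their interior, $j-1$ disjoint cycles of length at most $\ell$ separating the two boundaries. We show that $\mathcal E_{n,K}$ forces many copies of these annuli, and then that such copies are rare.

\emph{Step 1.} By Lemma~\ref{lem:handles}, we may assume that $T_n$ does not contain $n/K^2$ disjoint cycles of length at most $\max(K,\ell)$ with non-disconnecting union. On $\mathcal E_{n,K}$, cut $T_n$ along the cycles given by this event. Let $\Gamma$ be the connected multigraph with a vertex for each piece and an edge for each cycle, where one-sided cycles give loops. The cycles outside a spanning tree of $\Gamma$ do not disconnect the surface, so $\Gamma$ has cycle rank at most $n/K^2$.

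Call a piece \emph{regular} if it is planar, has fewer than $K$ vertices and carries no loop of $\Gamma$. At most $2n/K$ pieces have $K$ vertices or more, and at most $n/K^2$ carry a loop. Each remaining irregular piece has at most $K$ neighbours in $\Gamma$, and contains a cycle of length less than $K$ crossed an odd number of times by a curve inside the piece. Selecting pairwise non-adjacent ones shows that there are at most $(K+1)n/K^2$ such pieces. So only $O(n/K)$ pieces are irregular.

A regular piece is not a leaf of $\Gamma$, since the cycles are $K$-essential. Thus $\Gamma$ has $O(n/K)$ leaves and cycle rank $O(n/K)$, and its vertices of degree at least $3$ have total degree $O(n/K)$. The regular pieces of degree $2$ are annuli. There are at least $\delta n-O(n/K)$ of them, and they form $O(n/K)$ paths of $\Gamma$, or a single cycle. If $K$ is large in terms of $j$ and $\delta$, we find $\delta n/(4j)$ vertex-disjoint annuli in $T_n$, each made of $j$ consecutive pieces. At least half of them have at most $m$ vertices. So $T_n$ contains at least $\delta n/(8j)$ copies of elements of $\mathcal A_j$.

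\emph{Step 2.} For an annulus $A$ with $|A|$ vertices, let $\pi(A)$ be the probability that $A$ embeds at the root of $T_n$. For each pair of boundary lengths, fix an annulus $A_0$ with no inner edge between boundary vertices, and with a face $f$ surrounded by inner vertices. Suppose that $|A|\geq|A_0|$. We can replace the copy of $A$ by $A_0$ and fill $f$ with any triangulation of the triangle having $|A|-|A_0|$ inner vertices. This preserves $n$, the type and the surface. The resulting rooted triangulation determines both the filling and the original one. Therefore $\pi(A)\,z_3(|A|-|A_0|)\leq1$, and by~\eqref{eq:52}, for all annuli,
\[ \pi(A)\leq C_\ell\,|A|^{5/2}x_c^{|A|}. \]

Coning off the second boundary of an annulus gives a triangulation of a polygon with a marked flag. As $\sum_k k\cdot k^{-5/2}<\infty$, the sum $w$ of $x_c^{|A|}$ over all annuli is finite, by~\eqref{eq:52} again. Cutting an element of $\mathcal A_j$ along $4$ of its $j-1$ cycles produces $5$ annuli, so
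\[ \binom{j-1}{4}\sum_{A\in\mathcal A_j}x_c^{|A|}\leq C_\ell\,w^5. \]
The expected number of copies of elements of $\mathcal A_j$ in $T_n$ is thus $O(n\,m^{5/2}j^{-4})$.

By Step 1 and Markov's inequality, $\limsup_n\P(\mathcal E_{n,K})=O(j^{-1/2})$ for $K$ large, with a constant that depends only on $\ell$, $\delta$ and $M$. We let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Given a vertex and two of its edges, we can split the vertex along these edges, which is the inverse of a contraction. This preserves the type, and is undone by contracting the new edge. By Lemma~\ref{lem:ratio},
\[ \E\Big[\sum_{v\in T_n}\binom{\deg v}{2}\Big]\leq\frac{3F_{n+1}}{2\,r_{n+1}}=O(n). \]
The root vertex is biased by its degree, so $\E[\deg\rho]$ is bounded. The law of $T_n$ is invariant under rerooting along a simple random walk, so tightness of the root degree implies tightness of all balls, as in~\cite[Section 4]{AS03}.

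Let $T$ be a subsequential limit. It is infinite and connected. Suppose that with positive probability it has a cycle that bounds no finite disc. Then there are $r,\ell,D$ and $\eta>0$ such that, with probability larger than $2\eta$, the ball $B_r(T)$ contains such a cycle of length at most $\ell$, and $B_{2r+2}(T)$ has at most $D$ flags.

For fixed $K$, being $K$-essential is a local property. So for large $n$ in the subsequence, with probability at least $\eta$, a proportion at least $\eta$ of the flags of $T_n$ have a $K$-essential cycle of length at most $\ell$ in their $r$-ball, and at most $D$ flags in their $(2r+2)$-ball. A greedy selection yields $\delta n$ disjoint such cycles, where $\delta>0$ does not depend on $K$. This contradicts Lemma~\ref{lem:essential}.

Hence every cycle of $T$ bounds a finite disc. The surface of $T$ is then simply connected and non-compact, so it is the plane.
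\end{proof}

\section{Asymptotic enumeration}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We showed in Section~\ref{sec:setup} that $\xi_n\to x$ in probability. By Lemma~\ref{lem:mono}, it follows that $r_n\to x$. This holds for all sequences $(h_n)$, and $x$ is continuous in $\theta$, so the convergence is uniform when $h/n$ stays bounded. Write $h=h_n$.

If $\theta=0$, Lemma~\ref{lem:rough} gives $\log\tau(\lceil\eps n\rceil,h)=\log h!+O(\eps n)$ for $n$ large. The ratios $r_m$ for $\eps n<m\leq n$ tend uniformly to $x_c$. We multiply them and let $\eps\to0$.

Suppose now that $\theta>0$. For $\nu>0$, let $a=a(\nu)$ solve $b(a)/S(a)=1+\nu$, which is~\eqref{eq:param} with $1/\nu$ in place of $\theta$. Set $x=x(a)$ and
\[ G=\frac{s\,S(a)}{6a},\qquad\Phi(\nu)=-\log(xG)-\nu\log x. \]
Differentiating, we find
\[ \frac{\mathrm dG}{\mathrm da}=-\frac{s^3}{6a^2},\qquad\frac{\mathrm d\log x}{\mathrm da}=\frac{s^2}{a\,b},\qquad\text{so that}\qquad-\frac{\mathrm d\log G}{\mathrm d\log x}=\frac bS=1+\nu. \]
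Consequently $\Phi'(\nu)=-\log x$. As $\nu\to0$, we have $a\to0$, $xG\to1/6$ and $\nu=O(a\log(1/a))$, so $\Phi(\nu)\to\log6$.

For small $\eps>0$, multiplying the ratios $r_m$ for $\eps h<m\leq n$ gives
\[ \log\tau(n,h)-\log\tau(\lceil\eps h\rceil,h)=h\big(\Phi(1/\theta)-\Phi(\eps)\big)+o(n). \]
By both items of Lemma~\ref{lem:rough},
\[ \log\tau(\lceil\eps h\rceil,h)=\log\big(h!\,(6\beta)^h\big)+O\big(\eps\log(1/\eps)\,h\big). \]
Letting $\eps\to0$, we get $\log\tau(n,h)=\log(h!\,\beta^h)+h\,\Phi(1/\theta)+o(n)$, which is the claimed formula.
\end{proof}

\end{document}
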